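# A holomorphic Berger theorem and the Kobayashi–Ochiai classification problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact Kähler manifold whose tangent bundle reduces holomorphically to a proper, connected, irreducible reductive subgroup of $GL_n(\mathbb C)$. We prove that either $c_1(X)=0$ or $X$ is Hermitian locally symmetric. No Kähler–Einstein, stability, flatness or projectivity hypothesis is made. In particular, every holomorphic conformal structure on a compact Kähler manifold of dimension at least three is flat. We also classify the compact Kähler manifolds with a holomorphic projective connection, and show that the connection is flat when $c_1\neq0$, as conjectured by Biswas and Dumitrescu.

## 1. Introduction

Throughout, $X$ is a compact connected Kähler manifold of dimension $n\ge2$. Chern classes are real and covers are connected. For $H\subset GL_n(\mathbb C)$, an *$H$-structure* is a holomorphic reduction of the frame bundle of $T_X$ to $H$. It is *flat* if it is locally constant in suitable coordinates.

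Balaji and Kollár [BK] defined the algebraic holonomy of a stable bundle and identified it with the smallest reductive structure group. Their guiding principle is that this group is large unless there is a geometric reason for it to be small. For the tangent bundle of a Kähler–Einstein manifold, Biswas [Bi] identified it with the complexified Riemannian holonomy, so that Berger's list applies. We show that the metric need not be assumed: a proper irreducible reduction forces it to exist.

### What was known

The main case is that of structures modelled on an irreducible Hermitian symmetric space of rank at least two, such as conformal structures. The rank-one counterpart is that of projective connections.

* Kobayashi and Ochiai [KO1–3] began the classification and settled the Kähler–Einstein case and the case of surfaces.
* Hwang and Mok [HM] settled irreducible reductive structures on uniruled projective manifolds. Biswas and McKay [BM1] treated Cartan geometries on Kähler manifolds containing a rational curve.
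* Jahnke and Radloff classified projective threefolds with a projective connection or a conformal structure [JR1, JR2]. In higher dimension they classified projective manifolds on which such a structure is *flat* [JR3, JR4]. They record in [JR4] that flatness of conformal structures is unknown and that a general classification "seems out of reach".
* Biswas and Dumitrescu [BD] conjectured that projective connections on compact Kähler manifolds with $c_1\ne0$ are flat. They proved this for projective threefolds.
* McKay [Mc2] obtained dichotomies for parabolic geometries on projective manifolds, in which the manifold is either the model or is covered by an abelian group scheme. The existence of nowhere flat geometries on such schemes is left open there.

### Results

**Theorem A.** *Let $H\subsetneq GL_n(\mathbb C)$ be a reductive algebraic subgroup whose identity component $H^0$ acts irreducibly. If $X$ has an $H$-structure, then one of the following holds.*

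1. *$c_1(X)=0$.*
2. *$X$ is an irreducible Hermitian symmetric space of compact type and rank at least two.*
3. *The universal cover of $X$ is an irreducible bounded symmetric domain of rank at least two.*

*In cases 2 and 3, $H^0$ is the complexified isotropy group and the structure is flat. In every case $X$ has a Kähler–Einstein metric for which the structure is parallel.*

*If $H^0$ is the complexified isotropy group of an irreducible Hermitian symmetric space, then in case 1 a finite étale cover of $X$ is a torus, and the structure is again flat.*

Taking $H=CO_n(\mathbb C)$ gives the following.

**Corollary 1.** *For $n\geq 3$, every holomorphic conformal structure on $X$ is flat. If one exists, then $X$ is the quadric $Q_n$, a finite étale quotient of a torus, or a quotient of the Lie ball.*

**Corollary 2.** *Suppose that $T_X$ is indecomposable on every finite étale cover. Unless $X$ is as in cases 1–3, the only reductive structure group of $T_X$ is $GL_n(\mathbb C)$.*

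*In particular, let $X$ be projective and simply connected, with $T_X$ stable for some polarization. Its algebraic holonomy is $GL_n(\mathbb C)$ unless $X$ is Calabi–Yau, hyperkähler, or Hermitian symmetric of rank at least two.*

Indeed, an $H$-structure gives an $H^0$-structure on a finite étale cover, so indecomposability makes $H^0$ irreducible. The second assertion uses [BK, Theorem 20(3)] and the Beauville–Bogomolov decomposition.

A *holomorphic projective connection* is given by local torsion-free holomorphic connections on $T_X$ whose differences have the form $(x,y)\mapsto\xi(x)y+\xi(y)x$. It is *flat* if it is locally isomorphic to that of $\mathbb P^n$. Let $\mathbb H$ be the upper half-plane.

**Theorem B.** *$X$ has a holomorphic projective connection if and only if some finite étale cover of $X$ is one of the following:*

1. *$\mathbb P^n$;*
2. *a complex torus;*
3. *a quotient of the unit ball;*
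4. *a quotient of $\mathbb H\times\mathbb C^{n-1}$ by a group of covering transformations of the form*

$$
(\tau,z)\longmapsto\left(\frac{a\tau+b}{c\tau+d},\ \frac{uz+\ell_1\tau+\ell_2}{c\tau+d}\right),\tag{1}
$$

*where $\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL_2(\mathbb R)$, $u\in O_{n-1}(\mathbb R)$ and $\ell_1,\ell_2\in\mathbb R^{n-1}$.*

*If $c_1(X)\neq0$, every holomorphic projective connection on $X$ is flat.*

Type 4 includes the families of abelian varieties over Shimura curves found in [JR1, JR3]. Both theorems rest on a structure theorem for parabolic geometries, which are defined in §2.

**Theorem C.** *Suppose that $X$ contains no rational curve and has a holomorphic parabolic geometry with simple model group. Then $\Omega_X$ is nef. After a finite étale cover, there is a holomorphic submersion $f:X\to Y$ onto a projective manifold whose fibres are complex tori, and $K_X=f^*A$ with $A$ ample. In particular, $K_X$ is semiample.*

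The base or the fibres may be points. For projective manifolds with nef cotangent bundle, Höring [Hö] obtained such a fibration assuming that $K_X$ is semiample. Abundance for projective varieties has recently been announced [OA]. We use neither result.

The proof has three steps. Foliations by curves on a flag bundle show that $\Omega_X$ is nef (§3). The local system of Killing fields then produces the torus fibration (§§4–5). It replaces the holonomy representation used for flat structures in [JR3, JR4, BM2]. Finally, the derivative of the period map is a prolongation of the structure algebra, and so vanishes in rank at least two (§6).

## 2. Preliminaries

### Parabolic geometries

Let $G$ be a complex simple group of adjoint type and $P$ a proper parabolic subgroup. Write
$$\mathfrak g=\bigoplus\mathfrak g_j=\mathfrak g_-\oplus\mathfrak g_0\oplus\mathfrak p_+$$
for the associated grading. The Levi subgroup $G_0$ is connected and acts faithfully on $\mathfrak g_-$.

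A *parabolic geometry* on $X$ is a holomorphic principal $P$-bundle $\mathcal G\to X$ with a holomorphic Cartan connection $\varpi$. Thus $\varpi$ is an equivariant $\mathfrak g$-valued coframe on $\mathcal G$ that reproduces the fundamental vector fields. Its curvature $\kappa=d\varpi+\frac12[\varpi,\varpi]$ is arbitrary. A *natural bundle* is one associated with an algebraic representation of $P$. Examples are $T_X=\mathcal G\times_P\mathfrak g/\mathfrak p$ and $\Omega_X=\mathcal G\times_P\mathfrak p_+$.

The geometry is *cominuscule* if $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$. Then $G/P$ is an irreducible compact Hermitian symmetric space, and $G_0\subset GL(\mathfrak g_{-1})$ is its complexified isotropy group. Identify $\mathfrak g_1$ with $\mathfrak g_{-1}^*$ by
$$\xi(x)=\operatorname{tr}\big(\operatorname{ad}[x,\xi]\,\big|\,\mathfrak g_{-1}\big).\tag{2}$$
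This pairing is half the Killing form. The formula
$$t(\xi)(x,y)=[[x,\xi],y]$$
defines a holomorphic tensor $t$ on $X$. The expression $\eta(t(\xi)(x,y))$ is symmetric in $x,y$ and in $\xi,\eta$. For $G/P=\mathbb P^n$,
$$t(\xi)(x,y)=\frac{\xi(x)y+\xi(y)x}{n+1}.\tag{3}$$

Every projective connection comes from a cominuscule geometry modelled on $\mathbb P^n$. When $G/P$ is cominuscule of rank at least two, every $G_0$-structure comes from a geometry modelled on $G/P$. These are the normal Cartan connections [ČS, §§3.1, 4.1]. Their construction uses only differentiation and equivariant linear algebra, so it applies holomorphically.

The next lemma is the standard description of Weyl structures [ČS, §5.1].

**Lemma 2.1.** *A holomorphic connection $D$ on $\det T_U$, for $U\subset X$ open, determines a $G_0$-structure on $U$, a holomorphic connection $\nabla^D$ on $T_U$ inducing $D$, and a holomorphic tensor. These three objects determine the geometry on $U$. In the cominuscule case,*
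$$\nabla^{D+\xi}=\nabla^D+t(\xi).\tag{4}$$

*Proof.* Let $\langle\,,\rangle$ be the Killing form. Define $e\in\mathfrak g_0$ by $\langle e,a\rangle=\operatorname{tr}(\operatorname{ad}a\,|\,\mathfrak g/\mathfrak p)$ for $a\in\mathfrak p$. It is central in $\mathfrak g_0$. The sum of the roots of $\mathfrak p_+$ has positive inner product with each of them, so $\operatorname{ad}e$ is invertible on $\mathfrak p_+$. Hence $e+\mathfrak p_+\cong P/G_0$.

The connection form of $D$ pulls back to $\langle\phi,\varpi\rangle$ for an equivariant map $\phi:\mathcal G|_U\to e+\mathfrak p_+$. Then $\phi^{-1}(e)$ is a reduction to $G_0$. On it, the components $\varpi_-,\varpi_0,\varpi_+$ are a soldering form, a connection inducing $D$, and a tensor.

In the cominuscule case, two such reductions differ by $\exp\zeta$ for a one-form $\zeta$. Their connections differ by $[\varpi_-,\zeta]=t(\zeta)$. Taking traces and using (2) gives $\zeta=\xi$. ∎

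Write $a(E)$ for the Atiyah class of a bundle $E$. In the cominuscule case, (4) gives the Kobayashi–Ochiai identity
$$a(T_X)=t\big(a(\det T_X)\big).\tag{5}$$

### Killing fields

Let $\mathcal K$ be the sheaf of holomorphic vector fields on $X$ that lift to $P$-invariant vector fields preserving $\varpi$. Such lifts are the parallel sections of a holomorphic linear connection [ČS, §1.5]. By parallel transport and the identity theorem, their germs continue along all paths. So $\mathcal K$ is a local system of finite-dimensional Lie algebras.

Let $\Phi:\mathcal G\to\mathbb V$ record $\kappa$ and its derivatives in the coframe $\varpi$, up to a sufficiently high order. It is an equivariant map to an algebraic $P$-module. Cartan's theorem on absolute parallelisms says that, at a general point, $\ker d\Phi$ consists of the values of the local vector fields preserving $\varpi$; see [St, Chapter VII] and [Me]. These fields commute with the fundamental fields, so they project to sections of $\mathcal K$.

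### Quoted results

**(Q1) Rational curves** [BM1, Theorem 2]. A parabolic geometry on $X$ is the lift of a geometry modelled on $G/P'$, for some $P'\supset P$, on a compact Kähler manifold $X'$ without rational curves. Here $X\to X'$ is a bundle with fibre $P'/P$. In particular, if the geometry is cominuscule and $X$ contains a rational curve, then $X=G/P$ with its standard geometry.

**(Q2) Nef bundles** [DPS]. On compact Kähler manifolds, nefness is preserved by pullbacks, quotients, extensions and tensor products. A nonzero section of the dual of a nef bundle vanishes nowhere. A nef bundle with $c_1=0$ has vanishing Chern classes.

**(Q3) Algebraicity** [Ou, Theorem 1.3]. Let $C$ be a compact connected submanifold of a compact Kähler manifold. Let $S_0$ be a connected locally closed submanifold containing $C$ as a hypersurface. If the conormal bundle of $C$ in $S_0$ is not pseudoeffective, then the Zariski closure of $S_0$ has dimension $\dim S_0$.

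This result, from a preprint of Ou, is needed only when $X$ is not projective.

**(Q4) Shafarevich morphisms** [CCE, Théorème 1]. Let $\rho$ be a representation of $\pi_1(X)$ whose image is torsion-free and Zariski dense in a semisimple group. There is a surjective morphism from $X$ to a normal projective variety of general type with the following property: $\rho$ has finite image on the fundamental group of every compact connected space mapping into a fibre.

**(Q5) Prolongations** (Cartan; Kobayashi–Nagano [KN]). For $\mathfrak h\subset\mathfrak{gl}(W)$, put
$$\mathfrak h^{(1)}=(W^*\otimes\mathfrak h)\cap(S^2W^*\otimes W).$$
If $\mathfrak h$ is irreducible and $\mathfrak h^{(1)}\ne0$, then $\mathfrak h$ is one of $\mathfrak{gl},\mathfrak{sl},\mathfrak{csp},\mathfrak{sp}$, or it is $\mathfrak g_0\subset\mathfrak{gl}(\mathfrak g_{-1})$ for a cominuscule $G/P$ of rank at least two. In the last case $\mathfrak h^{(1)}=\mathfrak g_1$, acting by the bracket. In dimension at least four, $\mathfrak{csp}^{(1)}=\mathfrak{sp}^{(1)}$.

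We also use Chevalley's theorem that a reductive subgroup of $GL_n(\mathbb C)$ is the stabilizer of finitely many tensors. A structure with reductive group is therefore defined by holomorphic tensor fields.

## 3. The cotangent bundle is nef

**Lemma 3.1.** *Let $M$ be a compact Kähler manifold and $\mathcal F\subset T_M$ a line subbundle. If no nonconstant map $\mathbb P^1\to M$ is tangent to $\mathcal F$, then $\mathcal F^*$ is nef.*

*Proof.* For projective $M$ this is the theorem of Bogomolov and McQuillan [BMQ]. In general, let $j:W\to M$ be a Kähler resolution of an irreducible subvariety. We first show that $j^*\mathcal F^*$ is pseudoeffective. Suppose it is not.

In $W\times M$, the foliation $0\oplus\mathcal F$ is nowhere tangent to the graph of $j$. Small pieces of the leaves through the graph sweep out a submanifold $S_0$, in which the graph has conormal bundle $j^*\mathcal F^*$. By (Q3), the Zariski closure of $S_0$ has dimension $\dim W+1$.

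Normalize this closure and resolve its singularities without changing the smooth locus. We obtain a compact Kähler manifold $S\to W$ containing $S_0$ as an open subset. The graph is a section, so the fibres are connected. A general fibre is a smooth curve mapping nonconstantly to a leaf, so it has positive genus.

The relative Bergman metric on $K_{S/W}$ is semipositively curved [BP, Cao]. Its weight is finite at every point of a general fibre, since the canonical system of that fibre has no base points. It therefore restricts to a semipositively curved singular metric along the section. There $K_{S/W}=j^*\mathcal F^*$, a contradiction.

Now fix a Kähler class $\omega$. Let $s_0$ be the infimum of the $s\ge0$ for which $c_1(\mathcal F^*)+s\omega$ is Kähler. Suppose $s_0>0$. The class $\alpha=c_1(\mathcal F^*)+s_0\omega$ is nef. For each irreducible subvariety $Z$ of dimension $p$ and each $1\le i\le p$, the first part gives
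$$\alpha^i\omega^{p-i}\cdot Z\ \ge\ s_0\,\alpha^{i-1}\omega^{p-i+1}\cdot Z\ \ge\ \cdots\ \ge\ s_0^i\,\omega^p\cdot Z>0.$$
By the Demailly–Păun criterion [DP], $\alpha$ is Kähler. This contradicts the choice of $s_0$, because the Kähler cone is open. ∎

Until the end of §5, $X$ satisfies the hypotheses of Theorem C. The foliations in the next proof are the foliations by circles studied by McKay [Mc1].

**Proposition 3.2.** *The natural bundles with fibres $\mathfrak g_j$, $j>0$, are nef, and so is $\Omega_X$. For every natural bundle $\mathcal E$, the bundle $\mathcal E\otimes K_X^c$ is nef for all large $c$.*

*Proof.* Choose a Borel subgroup $B\subset P$. Then $\pi:M=\mathcal G/B\to X$ is a bundle of flag varieties, and $M$ is compact Kähler. For each simple root $\alpha$ of degree one, the $B$-module $(\mathfrak b+\mathfrak g_{-\alpha})/\mathfrak b$ defines a line subbundle $\mathcal F\subset T_M$ on which $d\pi$ is injective. Since $X$ has no rational curve, Lemma 3.1 shows that $L=\mathcal F^*$ is nef.

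By Borel–Weil, $E=\pi_*L$ is associated with the irreducible summand of $\mathfrak g_1$ of lowest weight $\alpha$. Likewise $E_m=\pi_*L^m$ is the summand of $S^mE$ spanned by the $m$-th powers of the vectors in the lowest weight orbit.

Fix a Kähler form $\omega$ on $X$. Choose $C$ so that $c_1(K_{M/X}^{-1})+C\pi^*\omega$ is a Kähler class. It remains Kähler after adding $m\,c_1(L)$. Berndtsson's theorem [Be, Theorem 1.2] says that, for a smooth Kähler fibration, the direct image of $K_{M/X}$ twisted by a semipositive line bundle is Nakano semipositive. Apply it locally on $X$ to $L^m\otimes K_{M/X}^{-1}$, twisting the metric by a potential of $C\omega$. This gives a global metric on $E_m$ with curvature at least $-C\omega$, where $C$ is independent of $m$.

The lowest weight orbit spans each fibre of $E$. Hence, on the bundle $\mathbb P(E)$ of rank-one quotients, the pullback of $E_m$ surjects onto $\mathcal O(m)$. So $\mathcal O(1)$ has a metric with curvature at least $-(C/m)\omega$ for every $m$, and $E$ is nef.

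Every irreducible summand of $\mathfrak g_1$ arises in this way, and $\mathfrak g_j$ is a quotient of $\mathfrak g_1^{\otimes j}$. The first assertion follows from (Q2).

Finally, every $P$-module is filtered by irreducible $G_0$-modules. Since $G_0$ is reductive and acts faithfully on $\mathfrak p_+$, each of these is a summand of some $\mathfrak p_+^{\otimes a}\otimes(\det\mathfrak p_+)^{-b}$. The second assertion follows from (Q2). ∎

## 4. A covering family of torus quotients

The use of Rosenlicht's theorem in Step 2 below follows Gromov [Gr] and Dumitrescu [Du].

**Proposition 4.1.** *After a finite étale cover, there are meromorphic functions $u_1,\dots,u_N$ on $X$ with the following properties.*

* *If $D$ is the sum of their polar divisors, then $cK_X-D$ is pseudoeffective for some $c>0$.*
* *The Stein factorization of $(u_1,\dots,u_N)$ restricts, on a dense Zariski open set, to a proper submersion $g:X^0\to Z^0$ whose fibres are finite étale quotients of tori.*

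*Proof.* **Step 1: tensorial functions.** Call a meromorphic function $u$ *tensorial* if $s_1=us_0$ for holomorphic sections $s_0\ne0$ and $s_1$ of a natural bundle $\mathcal E$. Then $s_0$ is divisible by the polar divisor $D_u$, so it gives a nonzero map
$$\mathcal E^*\otimes K_X^c\longrightarrow K_X^c(-D_u).$$
For large $c$ the source is nef. On a suitable blow-up, the target is therefore a nef line bundle twisted by an effective divisor. Hence $cK_X-D_u$ is pseudoeffective. All the $u_i$ will be tensorial, which gives the first property.

**Step 2: curvature invariants.** Let $W\subset\mathbb V$ be the Zariski closure of $\Phi(\mathcal G)$. It is an irreducible affine $P$-variety. For $u\in\mathbb C(W)^P$, the ideal
$$\{b\in\mathbb C[W]:ub\in\mathbb C[W]\}$$
is nonzero and $P$-stable. Choose a nonzero finite-dimensional submodule $E$ in it. Evaluating $b$ and $ub$, for $b\in E$, defines two equivariant morphisms $W\to E^*$ whose ratio is $u$. Composing with $\Phi$ shows that $u$ defines a tensorial function on $X$.

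By Rosenlicht's theorem, finitely many such invariants have differentials whose common kernel, at a general point of $W$, is the tangent space of the $P$-orbit. Include them among the $u_i$. A tangent vector killed by all $du_i$ at a general point of $X$ then lifts to $\ker d\Phi$. By Cartan's theorem, at a general point,
$$\bigcap_i\ker du_i\ \subset\ \operatorname{im}\big(\mathrm{ev}:\mathcal K\otimes\mathcal O_X\to T_X\big).\tag{6}$$

**Step 3: monodromy.** After a finite étale cover, the Zariski closure $L$ of the monodromy group of $\mathcal K$ is connected. By Selberg's lemma we may also assume that the image of the monodromy in $L/\operatorname{Rad}L$ is torsion-free. Let $X\to\Sigma$ be the morphism that (Q4) attaches to this representation.

The function field of $\Sigma$ is generated by ratios of pluricanonical forms on a resolution. These forms pull back to holomorphic sections of tensor powers of $\Omega_X^{\dim\Sigma}$, so the ratios are tensorial. Add finitely many generators to the list $u_i$.

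Let $\mu:\widehat X\to X$ principalize the base ideals of the pencils defined by the $u_i$, and be an isomorphism outside their base loci. Let $g:\widehat X\to Z$ be the Stein factorization of the resulting map to $(\mathbb P^1)^N$. Then
$$\mu^*D\sim g^*D_Z+\Delta,\tag{7}$$
where $D_Z$ is Cartier, $\Delta$ is effective, and $\mu$ is an isomorphism away from $\Delta$.

Let $F$ be a general fibre of $g$, and put $j=\mu|_F$. Since $F$ maps to a point of $\Sigma$, the monodromy of $j^*\mathcal K$ lies in $\operatorname{Rad}L$. By Lie–Kolchin, $j^*\mathcal K\otimes\mathcal O_F$ is an iterated extension of flat line bundles. In particular, it is nef.

**Step 4: $j^*c_1(X)=0$.** Let $r$ be the generic rank of $\mathrm{ev}$. Since $F$ is general, $\bigwedge^r j^*\mathrm{ev}$ is nonzero. It is a section of the dual of the nef bundle $\bigwedge^r j^*\mathcal K\otimes\bigwedge^r j^*\Omega_X$, so it vanishes nowhere. Thus $j(F)$ lies in the open set where $\mathcal D=\operatorname{im}(\mathrm{ev})$ is a subbundle of rank $r$.

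The bundle $j^*\mathcal D$ is a quotient of $j^*\mathcal K\otimes\mathcal O_F$, and its dual is a quotient of $j^*\Omega_X$. Both are nef, so $c_1(j^*\mathcal D)=0$.

The distribution $\mathcal D$ is integrable because $\mathcal K$ is closed under brackets. By (6), $j$ maps $F$ into a leaf. The Bott connection then makes $j^*(T_X/\mathcal D)$ flat. Hence $j^*c_1(X)=0$.

**Step 5: conclusion.** A pseudoeffective class restricts to a pseudoeffective class on almost every fibre. Steps 1 and 4, together with (7), show that $-\Delta|_F$ is pseudoeffective for almost every $F$. As $\Delta|_F$ is effective, $F$ is disjoint from $\Delta$. So $g$ restricts to a proper submersion on a dense Zariski open subset of $X$.

Each fibre $F$ of this submersion has trivial normal bundle and $c_1(F)=0$. Its cotangent bundle is a quotient of $\Omega_X|_F$, hence nef, so $c_2(F)=0$. By Yau's theorem, $F$ is a finite étale quotient of a torus. ∎

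## 5. Proof of Theorem C

Over a small ball $U$, a smooth family of complex tori has the form $W=V/\Lambda$. Here $V$ is a vector bundle on $U$ and $\Lambda$ is a lattice of holomorphic sections. Each $\lambda\in\Lambda_{\mathbb C}$ defines a vertical holomorphic vector field $v_\lambda$. The compact group $\Lambda_{\mathbb R}/\Lambda$ acts on $W$ by biholomorphisms, which we call *flat translations*.

**Lemma 5.1.** *Flat translations preserve every holomorphic tensor on $W$, every holomorphic connection on $T_W$, and every parabolic geometry on $W$.*

*Proof.* Let $F$ be a fibre. The bundle $T_W|_F$ is an extension of two trivial bundles whose sections are fixed by flat translations. Every tensor bundle $\mathcal E|_F$ has an invariant filtration with quotients of this kind. So the compact group acts unipotently on $H^0(F,\mathcal E|_F)$, and therefore trivially. This proves the assertion for tensors.

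For a connection $\nabla$, it follows that $\lambda\mapsto\lambda^*\nabla-\nabla$ is a continuous homomorphism from a compact group to a vector space. It is therefore zero.

Finally, $\det T_W$ is trivial. By Lemma 2.1, a parabolic geometry on $W$ is determined by tensors and a connection. ∎

We now extend the flat translations across the singular fibres of $g$. Let $k$ be the fibre dimension, $\widetilde X$ the universal cover, and $\Gamma=\pi_1(X)$.

**Step 1: extension of the lattice.** Over a small ball in $Z^0$, the translation subgroup of the fundamental group of a fibre defines a finite Galois cover that is a family of tori. By Lemma 5.1, its fields $v_\lambda$ are Killing fields. The covering group preserves their lattice. They therefore define a local system of lattices $\Lambda\subset\mathcal K|_{X^0}$ of rank $2k$.

The local system $\mathcal K$ is defined on all of $X$, and $\pi_1(X^0)\to\Gamma$ is surjective. So $\Lambda$ extends to $X$, with monodromy $\rho:\Gamma\to GL(\Lambda)$. We obtain commuting holomorphic vector fields $v_\lambda$ on all of $\widetilde X$.

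**Step 2: completeness.** The Kähler class polarizes the real variation of Hodge structure $\Lambda_{\mathbb R}$ over $X^0$. Its period map is defined on the preimage $\widetilde X^0$ of $X^0$ and takes values in Siegel space, a bounded convex domain. By Riemann's extension theorem and the maximum principle, it extends to a map from $\widetilde X$ to Siegel space.

The Hodge norm $|\lambda|_x$ is thus continuous and equivariant on $\widetilde X$. Compactness of $X$ gives $|v_\lambda(x)|\le C|\lambda|_x$. The fields $v_\lambda$ annihilate the period map on $\widetilde X^0$, hence everywhere. So each flow line has bounded speed, and $\Lambda_{\mathbb R}$ acts on $\widetilde X$.

For $\lambda\in\Lambda$, the time-one flow covers the identity of $X^0$. Since $\widetilde X^0$ is connected and dense, this flow is an element of $\Gamma$.

**Step 3: the action is free.** Average the Kähler form $\omega$ over $\Lambda_{\mathbb R}/\Lambda$. The result is still $\Gamma$-invariant. Identify the $v_\lambda$, for real $\lambda$, with the real vector fields generating the action. The forms $\iota_{v_\lambda}\omega$ are now closed, and $Q(\lambda,\lambda')=\omega(v_\lambda,v_{\lambda'})$ is constant on $\widetilde X$. It is nondegenerate, as one sees on $\widetilde X^0$.

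Define $m:\widetilde X\to\Lambda_{\mathbb R}$ by $Q(\lambda,dm)=\iota_{v_\lambda}\omega$. Then
$$m(\lambda\cdot x)=m(x)+\lambda,\qquad m(\gamma x)=\rho(\gamma)m(x)+c(\gamma)\tag{8}$$
for a cocycle $c:\Gamma\to\Lambda_{\mathbb R}$. Consequently $\Lambda_{\mathbb R}$ acts freely and properly, $\Lambda$ is a normal subgroup of $\Gamma$, and $c|_\Lambda=\mathrm{id}$.

The map $\Lambda\otimes\mathcal O\to T_{\widetilde X}$ has generic rank $k$. By freeness it has rank at least $k$ everywhere. So the orbits form a regular holomorphic foliation, and $\widetilde Y=\widetilde X/\Lambda_{\mathbb R}$ is a simply connected complex manifold. The map $\widetilde X/\Lambda\to\widetilde Y$ is a smooth family of tori. Since it is proper, $\Gamma/\Lambda$ acts properly discontinuously on $\widetilde Y$.

**Step 4: removing the stabilizers.** The conditions that $c$ be a cocycle and that $c|_\Lambda=\mathrm{id}$ are rational linear equations in its values on finitely many generators. So they have a solution $c'$ with values in $\frac1q\Lambda$ for some integer $q\geq1$. The subgroup
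$$\Gamma'=\{\gamma:\ \rho(\gamma)\equiv1\bmod3,\ \ c'(\gamma)\in\Lambda\}$$
has finite index and contains $\Lambda$.

Suppose $\gamma\in\Gamma'$ fixes a point of $\widetilde Y$. After multiplying $\gamma$ by an element of $\Lambda$, we may assume $c'(\gamma)=0$. Some positive power $\gamma^r$ lies in $\Lambda$ and satisfies $c'(\gamma^r)=0$, so $\gamma^r=1$. Minkowski's lemma gives $\rho(\gamma)=1$. Thus $\gamma$ acts on the corresponding orbit as a translation of finite order. It fixes that orbit pointwise, so $\gamma=1$.

Therefore $\Gamma'/\Lambda$ acts freely on $\widetilde Y$. Replacing $X$ by $\widetilde X/\Gamma'$, we obtain a smooth torus fibration $f:X\to Y$. The base is Kähler, by fibre integration of $\omega^{k+1}$. Write $T_{X/Y}=f^*V$. Then $K_X=f^*A$, where
$$A=K_Y\otimes\det V^*.$$

**Step 5: a normal form.** We prove the following; compare [Cl].

> **(N)** $\widetilde X$ is the total space of $V$ over $\widetilde Y$. Each covering transformation acts by its natural linear action, followed by translation by an element of $\Lambda_{\mathbb R}$.

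The space $\widetilde X\to\widetilde Y$ is a holomorphic torsor under $V$. By (8), covering transformations move the smooth section $\sigma=m^{-1}(0)$ by constant elements of $\Lambda_{\mathbb R}$. Hence $\bar\partial\sigma$ descends to a $\bar\partial$-closed $V$-valued $(0,1)$-form on $Y$.

Regard $\Lambda_{\mathbb R}$ as a variation of weight one. By Deligne's theorem [Zu, §2], $H^1(Y,\Lambda_{\mathbb R})$ has a real Hodge structure of weight two with $(0,2)$-part $H^1(Y,V)$. So $H^1(Y,\Lambda_{\mathbb R})\to H^1(Y,V)$ is surjective. Moreover $\Lambda_{\mathbb R}\cong V$ as smooth real bundles, so every $\bar\partial$-exact form is the projection of an exact real form.

Thus $\bar\partial\sigma$ is the projection of a closed $\Lambda_{\mathbb R}$-valued one-form on $Y$. Write this form as $d\varphi$ on $\widetilde Y$. The section $\sigma-\varphi$ is holomorphic and is still moved by constants. Taking it as the zero section proves (N).

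**Step 6: $A$ is ample.** The functions $u_i$ descend to $Y$ and generate a field of transcendence degree $\dim Y$. So $Y$ is Kähler and Moishezon, hence projective, and $D=f^*D_Y$ with $D_Y$ big. Wedge a positive current in the class $cK_X-D$ with $\omega^k$ and push it forward. This shows that $cA-D_Y$ is pseudoeffective, so $A$ is big.

Write $A\sim_{\mathbb Q}A'+E$ with $A'$ ample and $E$ effective. By (N), a rational curve in $Y$ would lift to $X$, so there is none. For small rational $\varepsilon>0$ the pair $(Y,\varepsilon E)$ is klt, and the cone theorem shows that $K_Y+\varepsilon E$ is nef. The Hodge line bundle $\det V^*$ is nef by Griffiths' curvature formula. Hence
$$(1+\varepsilon)A\sim_{\mathbb Q}(K_Y+\varepsilon E)+\det V^*+\varepsilon A'$$
is ample. This proves Theorem C. ∎

## 6. Proof of Theorem A

In the next two propositions, $X$ has a cominuscule geometry and $f:X\to Y$ is the fibration just constructed.

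The first argument is related to the cubic condition of Donagi and Markman [DM]. Their condition says that the derivative of the period map of a Lagrangian torus fibration lies in $\mathfrak{sp}^{(1)}$.

**Proposition 6.1.** *If $G/P$ has rank at least two, the period map of $f$ is constant.*

*Proof.* Choose a symplectic basis of $\Lambda_{\mathbb R}$. In suitable local coordinates $(y,z)$, the fields $v_\lambda$ are spanned by
$$\partial_{z_a}\quad\text{and}\quad\sum_b\tau_{ab}(y)\,\partial_{z_b}.$$
The period matrix $(\tau_{ab})$ is symmetric, by the Riemann relations. By Lemma 5.1 and complex linearity, all these fields preserve the $G_0$-structure.

Fix a point over $y_0$ and a $G_0$-frame there. The field $\sum_b(\tau_{ab}(y)-\tau_{ab}(y_0))\partial_{z_b}$ vanishes at this point, so its linear part lies in $\mathfrak g_0$. For each covector $\eta\in\mathfrak g_1$ we therefore obtain an element
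$$\Theta_\eta=\sum_{a,b}\eta(\partial_{z_a})\,d\tau_{ab}\otimes\partial_{z_b}\ \in\ \mathfrak g_0.$$
The symmetry of $(\tau_{ab})$ gives $\xi\circ\Theta_\eta=\eta\circ\Theta_\xi$. So $\Theta$ lies in the first prolongation of $\mathfrak g_0$ acting on $\mathfrak g_1$.

By (Q5), applied to the opposite grading, $\Theta_\eta=[w,\eta]$ for some $w\in\mathfrak g_{-1}$. Each $\Theta_\eta$ kills the vertical vectors and takes vertical values, so its trace is zero. By (2), $\eta(w)=0$ for every $\eta$. Thus $w=0$ and all $d\tau_{ab}$ vanish. ∎

**Proposition 6.2.** *Suppose that $\dim Y>0$ and the period map is constant. Then $k=0$, and $\widetilde X$ is the bounded symmetric domain dual to $G/P$.*

*Proof.* The bundle $V$ is unitary flat, so $c_1(K_Y)=c_1(A)$. By Aubin–Yau, $Y$ has a Kähler–Einstein metric with Einstein constant $-1$. By (N), its product with the flat Hodge metric descends from $\widetilde Y\times\mathbb C^k$ to $X$. Let $T_X=T'\oplus T''$ be the parallel splitting, where $T''=f^*V$.

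Grade tensors by giving $T'$, $T'^*$ and $T''$ the weights $1$, $-1$ and $0$. The mean curvature acts on tensors of weight $w$ as $-w$. By Bochner's formula [Ko, Chapter III, §1], holomorphic tensors of positive weight vanish, and those of weight zero are parallel. Thus
$$t=t_0+t_{-1}+t_{-2},\qquad t_0\text{ parallel}.$$

We claim that $t_0$ is pointwise isomorphic to $t$. Rescaling $T'$ shows that $t_0$ lies in the closure of the $GL_n$-orbit of $t$, so it suffices to show that this orbit is closed. Choose a Hermitian metric on $\mathfrak g_{-1}$ invariant under a maximal compact subgroup of $G_0$. The moment map at $t$ commutes with this irreducible group, so it is scalar. It is traceless because scalars fix $t$. Hence it is zero, and the orbit is closed by the Kempf–Ness theorem.

In particular, the endomorphisms $t_0(\xi)(x,\cdot)$ span a conjugate of $[\mathfrak g_{-1},\mathfrak g_1]=\mathfrak g_0$, and so act irreducibly.

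Regard the curvature $R$ as a $(0,1)$-form with values in $\Omega_X\otimes\operatorname{End}T_X$. Its trace $r$ is a parallel $(0,1)$-form whose values span $T'^*$. By (5), $R-t(r)$ is $\bar\partial$-exact. The values of $R$ and of $r$ have weight $-1$. Taking the component of that weight shows that $R-t_0(r)$ is $\bar\partial$-exact.

Since the Ricci tensor is parallel, the Bianchi identity gives $\bar\partial^*R=0$. The form $t_0(r)$ is parallel. So $R-t_0(r)$ is both exact and coclosed, and
$$R=t_0(r).\tag{9}$$

Now $R$ takes values in $S^2T'^*\otimes T'$. By (9), the same holds for $t_0(\xi)$ whenever $\xi\in T'^*$. Since $t_0$ has weight zero and is symmetric in its two covector arguments, it follows that
$$t_0\in(S^2T'^*\otimes S^2T')\oplus(S^2T''^*\otimes S^2T'').$$
Every $t_0(\xi)(x,\cdot)$ therefore preserves $T'\ne0$. Irreducibility forces $T''=0$.

Hence $k=0$, and $R=t(r)$ is parallel. So $X$ is Hermitian locally symmetric, with negative Ricci curvature and complexified holonomy representation $(\mathfrak g_0,\mathfrak g_{-1})$. This identifies $\widetilde X$ with the dual of $G/P$. ∎

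*Proof of Theorem A.* The three alternatives are unaffected by finite étale covers; for the second, recall that Fano manifolds are simply connected. So we may first assume that $H$ is connected.

We reduce to the cominuscule case by the prolongation argument used in [HM]. Put $W=\mathbb C^n$. The Atiyah class $a(T_X)$ lies in the first cohomology of the bundle associated with $W^*\otimes W^*\otimes W$. It comes from the submodule $W^*\otimes\mathfrak h$, because of the $H$-structure. It also comes from $S^2W^*\otimes W$, because coordinate connections are torsion-free. By complete reducibility, there is an $H$-invariant decomposition compatible with both submodules. So $a(T_X)$ comes from their intersection $\mathfrak h^{(1)}$.

If $c_1(X)\neq0$, the trace $\mathfrak h^{(1)}\to W^*$ is therefore nonzero. As $H\neq GL_n$, (Q5) gives $H=G_0$ for a cominuscule $G/P$ of rank at least two.

Now suppose $H=G_0$, with no assumption on $c_1$, and take the normal Cartan connection. If $X$ contains a rational curve, (Q1) gives case 2 with the standard structure. Otherwise apply Theorem C. If $Y$ is a point, a finite étale cover of $X$ is a torus. The tensors defining the structure are constant there, so the structure is flat. If $\dim Y>0$, Propositions 6.1 and 6.2 give case 3.

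Return to the original $X$ and $H$. In case 1, Yau's theorem gives a Ricci-flat metric, and all holomorphic tensors are parallel. In cases 2 and 3 the symmetric metric is Kähler–Einstein. There $H$ contains the scalars, so the structure is defined by sections of tensor powers of $\operatorname{End}T_X$. These are parallel by Bochner's formula.

Finally, in case 3 the lifted $H^0$-structure is parallel and $H^0$ is the complexified holonomy group. It is thus a complexified holonomy bundle of the symmetric domain, which is constant in Harish-Chandra coordinates. ∎

## 7. Proof of Theorem B

The four listed types have flat projective structures. For type 4, note that the maps (1) are projective transformations in the coordinates $[\tau:z:1]$. Projective connections, when they exist, form an affine space over the trace-free holomorphic sections of $S^2\Omega_X\otimes T_X$. Their existence therefore descends from finite étale covers by averaging.

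Conversely, suppose that $X$ has a projective connection. If $X$ contains a rational curve, (Q1) gives $\mathbb P^n$ with its standard connection. Otherwise pass to the fibration $f:X\to Y$ of Theorem C. If $Y$ is a point, $X$ is a torus. If $k=0$, Proposition 6.2 shows that $X$ is a ball quotient. Assume from now on that $k>0$ and $\dim Y>0$. The argument parallels that of [JR3] for abelian schemes.

**The base is a curve.** By (N), there are local holomorphic sections $\sigma_i:U_i\to X$ that differ by flat translations. These translations respect the identifications $\sigma_i^*T_X=T_{U_i}\oplus V|_{U_i}$.

Choose holomorphic connections $D_i$ on $A^{-1}|_{U_i}$. Put $\beta_{ij}=D_j-D_i$ and $\nabla_i=\nabla^{f^*D_i}$. Lemma 5.1 gives $\sigma_i^*\nabla_i=\sigma_j^*\nabla_i$ on overlaps. The diagonal blocks of $\sigma_i^*\nabla_i$ are local connections on $V$ and on $T_Y$. By (3) and (4), their differences are
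$$v\mapsto\frac{\beta_{ij}(x)v}{n+1}\qquad\text{and}\qquad y\mapsto\frac{\beta_{ij}(x)y+\beta_{ij}(y)x}{n+1}$$
in the direction $x\in T_Y$. Put $h=c_1(A)/(n+1)$. Computing Chern classes from these Atiyah cocycles gives
$$\operatorname{ch}(V)=k\,e^{-h},\qquad c_1(K_Y)=(\dim Y+1)h.$$

The polarization gives an exact sequence $0\to V^*\to\Lambda\otimes\mathcal O_Y\to V\to0$ with flat middle term. Hence $0=2\operatorname{ch}_2(V)=kh^2$. Since $h$ is ample, $Y$ is a curve. Its genus is at least two, and
$$2\deg V^*=k\deg K_Y.\tag{10}$$

**Uniformization.** Equation (10) is the equality case of Arakelov's inequality. We recall its consequence, due to Viehweg and Zuo [VZ].

The Higgs bundle $V^*\oplus V$, with Higgs field $\theta:V^*\to V\otimes K_Y$, is polystable of degree zero [Si]. Its Higgs subsheaves $\ker\theta$ and $V^*\oplus(\operatorname{im}\theta\otimes K_Y^{-1})$ have nonpositive degree. This gives
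$$2\deg V^*\le(\operatorname{rk}\theta)\deg K_Y.$$
By (10), $\theta$ has rank $k$. Its source and target have equal degree, so it is an isomorphism.

The Higgs bundle is therefore $(K_Y^{1/2}\oplus K_Y^{-1/2})\otimes E$, where $E=V\otimes K_Y^{1/2}$. Each subbundle of $E$ gives a Higgs subbundle, so $E$ is polystable of degree zero. By Narasimhan–Seshadri, it comes from a unitary local system $\mathbb E$. Simpson's correspondence gives
$$\Lambda_{\mathbb C}\cong\mathbb L_{\mathbb C}\otimes\mathbb E,$$
compatibly with the Hodge decompositions. Here $\mathbb L$ is the real uniformizing variation of rank two. On $\widetilde Y=\mathbb H$, it consists of the sections $(\ell_1\tau+\ell_2)\partial_\tau^{1/2}$ of $K^{-1/2}$ with $\ell_1,\ell_2$ real.

Consider the constant linear maps $\mathbb L_{\mathbb C}\to\Lambda_{\mathbb C}$ that respect the Hodge decomposition at every point of $\mathbb H$. They form the space $\mathbb E$, because an endomorphism of $\mathbb C^2$ preserving infinitely many lines is scalar. This space is stable under complex conjugation. Hence $\Lambda_{\mathbb R}=\mathbb L\otimes\mathbb E_{\mathbb R}$, where $\mathbb E_{\mathbb R}$ has bounded, and thus orthogonal, monodromy.

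So the total space of $V$ over $\mathbb H$ is $\mathbb H\times\mathbb C^k$, and $\Lambda_{\mathbb R}$ consists of the sections $\ell_1\tau+\ell_2$ with $\ell_i\in\mathbb R^k$. The linear action on the fibres is $z\mapsto uz/(c\tau+d)$. Statement (N) now gives (1).

**Flatness.** It remains to treat types 3 and 4. Let $s\in H^0(X,S^2\Omega_X\otimes T_X)$ be the trace-free difference between a given projective connection and the standard one.

On a ball quotient, the curvature is
$$R_{i\bar l}{}^{a}{}_{b}=-c\,(g_{i\bar l}\delta^a_b+g_{b\bar l}\delta^a_i),\qquad c>0.$$
Put $q_{jk}=\nabla_is^i_{jk}$. Since $s$ is holomorphic, symmetric and trace-free, commuting derivatives gives
$$\nabla_{\bar l}\,q_{jk}=c(n-1)\,g_{b\bar l}\,s^b_{jk}.$$
Integration by parts yields $\|q\|^2=-c(n-1)\|s\|^2$. Hence $s=0$.

In type 4, Lemma 5.1 and complex linearity show that $s$ is invariant under $z\mapsto z+\ell_1\tau+\ell_2$ for all complex $\ell_1,\ell_2$. So its coefficients are independent of $z$. At each point it is also fixed by all shears $\partial_\tau\mapsto\partial_\tau+v$, $v\in V$.

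These shears form the unipotent radical of the stabilizer of the hyperplane $V$. Their invariants in the irreducible module $(S^2T^*\otimes T)_0$ form an irreducible module for the Levi factor. The invariants contain $d\tau^2\otimes V$, and so equal it. Thus $s=d\tau^2\otimes\varphi(\tau)\partial_z$. In the coordinates $(\tau,z+\psi(\tau))$, where $\psi''=\varphi$, the connection becomes the standard one. It is therefore flat. ∎

## 8. Regular parabolic geometries

Write $\mathfrak g^i=\bigoplus_{j\ge i}\mathfrak g_j$. A parabolic geometry is *regular* if $\kappa(\mathfrak g^i,\mathfrak g^j)\subset\mathfrak g^{i+j+1}$ for all $i,j<0$.

**Corollary 3.** *Suppose that $X$ has a regular holomorphic parabolic geometry with simple model group. Then $X$ is a holomorphic bundle of flag varieties, possibly points, over a manifold $X'$. Up to a finite étale cover, $X'$ is a point, a torus, a quotient of an irreducible bounded symmetric domain, or of type 4 in Theorem B.*

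*Proof.* Take $X'$ and $P'$ from (Q1), and assume $P'\neq G$. If $G/P'$ is cominuscule, Theorem A or B applies to $X'$. In the case of $\mathbb P^m$, the projective connection is obtained by symmetrizing the connections $\nabla^D$.

Otherwise, choose root vectors $x,y$ of $P'$-degree $-1$ with $[x,y]\ne0$. Let $T^{-1}\subset T_{X'}$ be the distribution of degree $-1$. By Proposition 3.2, its annihilator has nef determinant. Demailly's theorem [De] says that a distribution on a compact Kähler manifold is integrable if the determinant of its annihilator is pseudoeffective. So $T^{-1}$ is integrable.

Consequently
$$\varpi\big([\varpi^{-1}x,\varpi^{-1}y]\big)=[x,y]-\kappa(x,y)$$
has no component of $P'$-degree $-2$. Thus $\kappa(x,y)$ has a nonzero component along the root vector $[x,y]$. This contradicts regularity for $P$. ∎
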